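\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Dcr}{\mathcal{D}^{\mathrm{cr}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
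\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Finite length and finite generation]{Finite Length over Differential Operators and Finite Generation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the graded rings of characteristic zero that have finite length as modules over their differential operators: they are those whose cotangent bundle has a symplectic affinization. The rings in question are not assumed to be Noetherian, and include the invariants of arbitrary linear groups. We show that the existence of one simple submodule forces both the ring and its ring of differential operators to be finitely generated. The proof is by reduction to positive characteristic, and does not require operators to lift. As an application, we show that operators of order less than $p$ do lift.
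\end{abstract}

\maketitle

\section{Introduction}

The ring of differential operators $D_{R|\CC}$ of a singular algebra $R$ can be badly behaved. For the cone over a plane cubic it is neither Noetherian nor finitely generated, and $R$ has an infinite chain of $D_{R|\CC}$-submodules \cite{BGG}. Levasseur and Stafford \cite[\S0.13]{LS} asked when $D_{R|\CC}$ is well behaved, and when $R$ is a simple module over it. Gorenstein rational singularities do not suffice \cite{Mallory}. Good behavior has been established family by family: for invariants of finite groups \cite{Kantor}, of tori \cite{Musson}, of the classical representations \cite{LS} and of $2$-large actions \cite{Schwarz}, and for Braverman--Kazhdan spaces \cite{Hsu}. Schwarz conjectured that $\gr D_{R|\CC}$ is finitely generated for all invariant rings of reductive groups \cite{SchwarzICM,Schwarz}.

In many of these families, the ring of functions on the cotangent bundle of the smooth locus is known to be finitely generated, with symplectic singularities in the sense of \cite{Beauville}. This was proved by Gannon for basic affine spaces \cite{Gannon}, and by Fu and Liu for horospherical spaces \cite{FL1} and $2$-large quotients \cite{FL2}. Fu and Liu ask for which cones it holds \cite[\S1.2]{FL1}.

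Smith and Van den Bergh \cite{SVdB} proposed to study $D_{R|\CC}$ by reduction modulo $p$. The obstacle is that an operator in characteristic $p$ need not lift. Jeffries \cite{Jeffries} expressed the obstruction in terms of local cohomology, and Jeffries and Singh \cite{JS} showed that it is nonzero already for determinantal hypersurfaces.

In this paper, we show that the module-theoretic and geometric conditions above are equivalent, and that they imply finite generation of $R$ itself. Call a graded $\CC$-algebra $R\neq\CC$ \emph{admissible} if
\begin{itemize}
\item it is a graded subalgebra of a finitely generated $\NN$-graded domain $S$ with $S_0=\CC$, and
\item $R=\Gamma(U,\cO_U)$ for a smooth quasi-affine variety $U$.
\end{itemize}
Finitely generated normal $\NN$-graded domains with $R_0=\CC$ are admissible. So are the invariant rings $\CC[V]^G\neq\CC$ of all subgroups $G\subseteq\mathrm{GL}(V)$ \cite{Winkelmann}, among them the counterexamples to Hilbert's fourteenth problem \cite{Nagata}.

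\begin{theoremx}\label{THM-A}
Let $R=\Gamma(U,\cO_U)$ be admissible, and $B=\Gamma(T^*U,\cO)$. The following are equivalent:
\begin{enumerate}
\item $R$ has finite length as a $D_{R|\CC}$-module.
\item $R$ has a simple $D_{R|\CC}$-submodule.
\item $B$ is finitely generated, and $\Spec B$ has symplectic singularities.
\end{enumerate}
If these hold, then $R$ is finitely generated and of klt type, $\Spec B$ is terminal, and $\gr D_{R|\CC}=B$. In particular, $D_{R|\CC}$ is finitely generated, and left and right Noetherian.
\end{theoremx}

Thus a counterexample to Hilbert's fourteenth problem never has a simple $D_{R|\CC}$-submodule. At the other extreme, the invariants of a reductive group form a simple module \cite[Proposition~3.1]{Smith}, so Schwarz's conjecture for linear actions is a special case. We also deduce that if the ring of differential operators of a finitely generated graded domain, normal or not, is simple, then it is Noetherian; see Corollary~\ref{cor-simple}.

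Theorem~\ref{THM-A} yields a positive answer to a truncated form of the lifting question \cite[Question~5.1.2]{SVdB}. By \cite{JS}, the bound on the order cannot be omitted.

\begin{theoremx}[see Theorem~\ref{thm-lift}]\label{THM-B}
Let $R$ be a finitely generated flat graded $\ZZ$-algebra such that $R\otimes\CC$ is admissible and satisfies the conditions of Theorem~\ref{THM-A}. For all but finitely many primes $p$, every differential operator on $R/pR$ of order less than $p$ lifts to $R$.
\end{theoremx}

The main implication is (2)$\Rightarrow$(3). To prove it, we reduce operators modulo $p$ into the ring of crystalline operators, which is an Azumaya algebra on the cotangent bundle \cite{BMR}. A simple submodule produces an idempotent of rank less than $p$. This idempotent splits the Azumaya algebra at the valuations we need to study, and the splitting bounds the poles of the symplectic form. Finite generation then follows from \cite{BCHM}. The idea of extracting symmetric tensors from characteristic polynomials of crystalline operators appears in recent work of Li on $D$-affine projective varieties \cite{Li}.

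We note the limits of these results. The grading is used in an essential way. We do not determine when $D_{R|\CC}$ is a simple ring, or for which $R$ operators of all orders lift.

\section{Differential operators and their symbols}

Throughout Sections 2--5, $R$ is admissible, $K$ is its fraction field, $d$ is the transcendence degree of $K$, and $D=D_{R|\CC}$.

\subsection*{Symbols}

The elements $f$ for which $R_f$ is finitely generated and smooth form an ideal. It is stable under automorphisms, hence homogeneous. Enlarging $U$, we may therefore assume that it is a finite union of sets $\Spec R_f$ with $f$ homogeneous. We have $D=\Gamma(U,\cD_U)$.

Set $W=T^*U$, and let $F$ be its function field. The ring $B=\bigoplus_n\Gamma(U,\Sym^nT_U)$ consists of the symmetric multiderivations of $R$, so it does not depend on $U$. It is a Poisson algebra containing $\gr D$. We call $n$ the \emph{order}, and reserve \emph{degree} for the gradings on $B$ and $D$ that come from $R$. Since $D$ contains the Euler operator $E$, every $D$-submodule of $R$ is a homogeneous ideal. We write $\theta$ for the Liouville form on $W$, and set $\omega=d\theta$ and $\mu=\omega^d$.

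\subsection*{Coordinates}

Fix a transcendence basis $x_1,\dots,x_d\in R$ of $K$, consisting of homogeneous elements of the same degree $m$. Let $\partial_i$ be the dual derivations of $K$, and $\xi_i$ their symbols. The coefficients of an operator can be recovered from its values on monomials in the $x_i$, and those of a symbol from its iterated brackets with the $x_i$. Hence
\begin{equation}\label{eq-coeff}
D\subseteq\bigoplus_\alpha R\,\partial^\alpha\qquad\text{and}\qquad B\subseteq R[\xi_1,\dots,\xi_d].
\end{equation}
Define the \emph{weight} by $\wt=\deg+(m+1)\ord$. On $R$ it is the degree, and $\wt\xi_i=1$. So $B$ is $\NN$-graded by weight, with finite-dimensional pieces and with $\CC$ in weight zero. The form $\mu$ has weight $d(m+1)$.

\begin{lemma}\label{lem-c}
Let $I\subseteq R$ be a nonzero homogeneous ideal. There exist a homogeneous $c\in I$ of positive degree, and a finitely generated normal $\NN$-graded ring $R^+$ with $R^+_0=\CC$ and $R\subseteq R^+\subseteq R_c$, such that:
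\begin{enumerate}
\item $\Spec R_c$ is contained in $U$ and is \'etale over $\Spec\CC[x]$;
\item $c\,\partial_i\in D$ for all $i$;
\item $c\,\omega_{R^+}\subseteq R^+\,dx_1\wedge\dots\wedge dx_d$, where $\omega_{R^+}$ is the module of top forms on the smooth locus of $\Spec R^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $c$ satisfying (1), and a finitely generated normal graded subalgebra $R'\subseteq R$ containing $c$ with $R'_c=R_c$. Extend the valuation $w$ of a minimal prime of $cR'$ to the fraction field of $S$. Since $S$ is finitely generated, there is a constant $\kappa'$ with $w(f)\geq-\kappa'\deg f$ for all homogeneous $f\in S$. Hence there is $\kappa\in\NN$ with $c^{\kappa j}R_j\subseteq R'$ for all $j$. Let
\[R^+=\bigoplus_{j\geq0}c^{-\kappa j}R'_{j(1+\kappa\deg c)},\]
which is isomorphic to a Veronese subring of $R'$. Conditions (2) and (3) hold once $c$ is replaced by a power.
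\end{proof}

We fix such $c$ and $R^+$. If $R$ has a simple submodule $I$, we take $c\in I$.

\subsection*{Valuations}

A \emph{divisorial valuation} of a function field is a positive rational multiple of the order of vanishing along a prime divisor $G$ on a smooth model. \emph{Log coordinates} are \'etale coordinates $t_1,t_2,\dots$ at the generic point of $G$ such that $t_1$ defines $G$; the others are then units. For a differential form $\beta$, let $v(\beta)$ be the least value of its coefficients with respect to the basis $d\log t_i$. The $d\log t_i$ form a basis for the module spanned over the valuation ring by all $d\log f$, so this does not depend on the coordinates. In characteristic zero, any transcendence basis whose initial forms in the graded ring of $v$ are algebraically independent gives a basis of the same module, as one sees by a monomial change of variables. We have
\[v(d\beta)\geq v(\beta)\qquad\text{and}\qquad v(\beta\wedge\beta')\geq v(\beta)+v(\beta').\]
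If $v=\ord_G$ on $F$, then $v(\mu)-1$ is the order of vanishing of $\mu$ along $G$.

Let $w$ be a divisorial valuation of $K$ with log coordinates $t_i$. Let $\vartheta_i=t_i\,\partial/\partial t_i$, with symbols $\zeta_i$. For operators and symbols, we set
\[w\Big(\sum a_\alpha\vartheta^\alpha\Big)=\min w(a_\alpha)\qquad\text{and}\qquad\widetilde w\Big(\sum a_\alpha\zeta^\alpha\Big)=\min w(a_\alpha).\]
Since $w(\vartheta_if)\geq w(f)$, we have $w(Pf)\geq w(P)+w(f)$ for every operator $P$ and $f\in K$.

\subsection*{Models}

For a smooth scheme over a base, $\Dcr$ denotes the sheaf of crystalline differential operators, that is, the enveloping algebra of the tangent Lie algebroid. It agrees with $\cD$ in orders $n$ for which $n!$ is invertible.

A \emph{model} consists of a finitely generated subring $A\subseteq\CC$ and flat $A$-forms $U_A$ and $R^+_A$ of finite type, over which the gradings, the $x_i$ and $c$ are defined. A \emph{fiber} is a homomorphism $A\to k=\overline{\FF}_p$; a subscript $k$ denotes base change along it. After enlarging $A$, we may assume that $R_A^+/cR_A^+$ is $A$-flat, that each $U_k$ is smooth and irreducible, that each $R^+_k$ is a normal domain, and that conditions (1)--(3) of Lemma~\ref{lem-c} hold over $A$ and in each fiber. Let $K_k$ and $F_k$ be the function fields of $U_k$ and $W_k$, and set
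\[B_k=\Gamma(W_k,\cO)\cap R_k^+[\xi],\qquad\Lambda=\operatorname{image}\big(\Gamma(U_A,\Dcr)\otimes_Ak\to\Gamma(U_k,\Dcr)\big).\]
The flatness assumption gives $R^+_A[1/c]\cap R^+=R_A^+$. Together with \eqref{eq-coeff}, this shows that
\begin{equation}\label{eq-Lambda}
\Lambda\subseteq\bigoplus_\alpha R^+_k\,\partial^\alpha\qquad\text{and}\qquad\Lambda\cdot c\subseteq R_k^+.
\end{equation}

By enlarging $A$ further, we can arrange any finite amount of the following.
\begin{itemize}
\item A given element of $D$ lies in $\Gamma(U_A,\Dcr)$. We always assume this for $E$ and the $c\,\partial_i$.
\item A given weight space of $B_k$ is spanned by reductions of elements of $B$. Indeed, by \eqref{eq-coeff} the weight space of $B$ is cut out of that of $R^+[\xi]$ by the linear conditions of regularity on $W$, and generic freeness applies.
\item A given divisorial valuation and its log coordinates spread out to each fiber, and the value of a given function, form or operator is unchanged by reduction. We use the same letter for the reduced valuation.
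\end{itemize}

\subsection*{The Azumaya algebra}

Fix a fiber. By \cite[Lemma~1.3.2, Theorem~2.2.3]{BMR}, the $p$-linear ring map $\iota$ given by $\iota(f)=f^p$ on functions and $\iota(\delta)=\delta^p-\delta^{[p]}$ on vector fields identifies $\cO_{W_k}$ with the center of $\Dcr$. With this identification, $\Dcr$ is an Azumaya algebra of degree $p^d$ on $W_k$. Its restriction to the generic point of the zero section is $\End_{K_k^p}(K_k)$.

Let $\mathcal A$ be its generic fiber, a central simple $F_k$-algebra. It is generated by the $x_i$ and $x_i\partial_i$, where $x_i^p=\iota(x_i)$ and $(x_i\partial_i)^p-x_i\partial_i=\iota(x_i\xi_i)$. So, up to passing to the opposite algebra, $\mathcal A$ is the tensor product of the cyclic algebras $[x_i\xi_i,x_i)$. For any field $L$ of characteristic $p$, the rule $a\,d\log b\mapsto[a,b)$ identifies the $p$-torsion of the Brauer group with the quotient of $\Omega^1_L$ by the forms $\gamma-\mathsf C\gamma$, where $\gamma$ is closed and $\mathsf C$ is the Cartier operator \cite[Theorem~9.2.4]{GS}. The class of $\mathcal A$ is thus $\pm\theta$, as is known from \cite{BB,OV}. Consequently, for an extension field $L$ of $F_k$,
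\begin{equation}\label{eq-split}
\text{if $L$ splits $\mathcal A$, then $\theta=\gamma-\mathsf C\gamma$ for a closed form $\gamma\in\Omega^1_L$.}
\end{equation}

\begin{lemma}\label{lem-charpoly}
The reduced characteristic polynomial of any $P\in\Lambda$ has coefficients in $B_k$.
\end{lemma}
\begin{proof}
The coefficients are regular on $W_k$. Since $\iota(\xi_i)=\partial_i^p$, the sum $\bigoplus R_k^+\partial^\alpha$ is a finitely generated module over $\iota(R_k^+[\xi])$. By \eqref{eq-Lambda} it contains all powers of $P$, so $P$ is integral over this normal ring.
\end{proof}

\section{Idempotents of small rank}

In this section, we assume that $R$ has a simple $D$-submodule $I$.

\begin{lemma}\label{lem-lower}
There is a finite set $\Sigma\subseteq D$ with the following property. For each $n\geq1$, some product $Q_n$ of $O(n)$ elements of $\Sigma$ satisfies $Q_n(c^{2n+1})=b_nc$ with $b_n\in\CC^\times$.
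\end{lemma}
\begin{proof}
The ring $D_{K|\CC}$ is left Noetherian. So the left ideal generated by all homogeneous elements of $D$ of negative degree is generated by a finite set $\Sigma'$ of such elements. Let $j_0$ be the least degree occurring in $I$. If $f\in I$ is nonzero and homogeneous of degree greater than $j_0$, then by simplicity some operator of negative degree does not kill $f$. Hence some element of $\Sigma'$ does not kill $f$. It follows that a product of $O(n)$ elements of $\Sigma'$ sends $c^{2n+1}$ to a nonzero element of $I_{j_0}$.

A $D$-endomorphism of $I$ is multiplication by an element of $K$ killed by the $\partial_i$, so it is a scalar. Let $h_1,\dots,h_s$ be a basis of $I_{j_0}$. By the density theorem, there are $P_i\in D$ with $P_i(h_l)=\delta_{il}\,c$. Take $\Sigma=\Sigma'\cup\{P_1,\dots,P_s\}$.
\end{proof}

From now on, we assume that $\Sigma$ is defined over our models. Then $b_nc\in R_A^+\cap cR^+=cR_A^+$, so $b_n\in A$.

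\begin{lemma}\label{lem-primes}
Fix a model. For all large $n$, there is a fiber in which $b_n\neq0$ and whose characteristic satisfies $mn<p\leq n^{1+1/d}$.
\end{lemma}
\begin{proof}
Write the domain $\mathcal R=R_A^+[1/c]$ as a quotient of a polynomial ring $\ZZ[u]$, and lift the $\partial_i$ to derivations of $\ZZ[u]$. Each element of $\Sigma$ then lifts to a differential operator on $\ZZ[u]$. Applying one of these raises the degree of a polynomial by a bounded amount, and multiplies the sum of the absolute values of its coefficients by at most a fixed polynomial in the degree. Hence $b_n=c^{-1}Q_n(c^{2n+1})$ is represented by a polynomial of degree $O(n)$ for which this sum is $n^{O(n)}$.

The fraction field of $\mathcal R$ is finite over a purely transcendental field $\QQ(y)$. The regular representation gives a homomorphism $\rho$ from $\mathcal R$ to a matrix ring over $\ZZ[y][1/g]$, where $0\neq g\in\ZZ[y]$ is chosen so that the matrices $g\rho(u_i)$ have entries in $\ZZ[y]$. For a suitable $l=O(n)$, the element $g\det(g^l\rho(b_n))$ is a nonzero polynomial in $\ZZ[y]$ with coefficients of size $n^{O(n)}$.

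By Chebyshev's estimate, the product of the primes in the stated range is at least $\exp(\frac12n^{1+1/d})$ for large $n$. So one of these primes $p$ does not divide the polynomial above. Reducing $\rho$ modulo $p$ gives a representation over $\FF_p(y)$ in which $b_n$ is invertible. Thus $b_n$ is not nilpotent in $A/pA$, and the Nullstellensatz provides the fiber.
\end{proof}

\begin{proposition}\label{prop-idem}
Every model has fibers of arbitrarily large characteristic $p$ in which some $P\in\Lambda$ acts on $K_k$ as an idempotent whose rank $r$ over $K_k^p$ satisfies $0<r<p$.
\end{proposition}
\begin{proof}
Take $n$ large, and a fiber as in Lemma~\ref{lem-primes}. By \eqref{eq-Lambda}, the graded $\Lambda$-module $M=\Lambda\cdot c$ has finite-dimensional pieces. It contains the basis $\{cx^\alpha:0\leq\alpha_i<p\}$ of $K_k$ over $K_k^p$. Let $\Lambda_0$ be the degree zero part of $\Lambda$. Its image $\overline\Lambda_0$ in $\End_{K_k^p}(K_k)$ acts faithfully on finitely many graded pieces of $M$, so it is finite-dimensional.

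Let $M'$ be a maximal proper graded submodule of $M$, and $L=M/M'$. Since $b_n\neq0$ in $k$, we have $c^{2n+1}\notin M'$.

We claim that $cg\notin M'$ for each nonzero polynomial $g\in k[x]$ of total degree at most $n$. Set $\nabla_i=c\,\partial_i\,c^{-1}$, so that $c^2\nabla_i=c^2\partial_i-c\,\partial_i(c)\in\Lambda$. The identity
\[c^{2j+2}\nabla_i=\big(c^2\nabla_i-2j\,c\,\partial_i(c)\big)c^{2j}\]
shows by induction that $c^{2n}\nabla^\alpha\in\Lambda$ for $|\alpha|\leq n$. Let $x^\alpha$ be a monomial of $g$ of top degree. Since $n<p$, the element $c^{2n}\nabla^\alpha(cg)$ is a nonzero scalar multiple of $c^{2n+1}$. This proves the claim.

So the pieces $L_j$ with $\deg c\leq j\leq\deg c+mn$ have total dimension at least $\binom{n+d}{d}$. Each nonzero $L_j$ is a simple $\overline\Lambda_0$-module on which $E$ acts by $j$. As $p>mn$, these modules are pairwise nonisomorphic, and $\overline\Lambda_0$ surjects onto $\prod_j\End_k(L_j)$. Lifting idempotents, we find $\binom{n+d}{d}$ nonzero orthogonal idempotents in $\overline\Lambda_0$. Their ranks add up to at most $p^d$. For large $n$ we have
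\[p^{d-1}\leq n^{d-1/d}<\binom{n+d}{d},\]
so one of the ranks is less than $p$.
\end{proof}

\section{Valuations and the symplectic form}

In this section, $N$ is an integer with $N\geq\max\{m,\,d\deg c\}$, and ``homogeneous'' refers to the weight unless stated otherwise.

The ring $B_k$ may be larger than the reduction of $B$. The next lemma shows that the extra elements are controlled by those of bounded weight. This use of the Frobenius trace is modeled on uniform global generation arguments such as that of \cite{Mustata}.

\begin{lemma}\label{lem-bounded}
Let $v$ be a real valuation of $F_k$ that is trivial on $k$, and let $\eta\geq0$. Suppose that $v(z)\geq\eta\wt z$ for all homogeneous $z\in B_k$ of weight at most $2N$. Then, for all homogeneous $z\in B_k$,
\[v(z)\geq\Big(\eta-\frac{2d\,v(c)}{N}\Big)\wt z.\]
\end{lemma}
\begin{proof}
Let $j=\wt z>0$, $q=p^e$ and $s=\lfloor Nq/j\rfloor$. The $x_i$ and $\xi_i$ form a $p$-basis of $F_k$, so there is a unique expansion
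\[z^s=\sum_{0\leq\alpha_i,\beta_i<q}g_{\alpha\beta}^q\,x^\alpha\xi^\beta.\]
Each $g_{\alpha\beta}$ is homogeneous of weight at most $N$. Define $\Phi$ by $\mathsf C^e(g\,dx\,d\xi)=\Phi(g)\,dx\,d\xi$. Then
\[c^dg_{\alpha\beta}=\Phi\Big(c^{dq}z^s\prod_ix_i^{q-1-\alpha_i}\xi_i^{q-1-\beta_i}\Big).\]
The Cartier operator preserves regular top forms on smooth varieties. Since $dx\,d\xi$ extends to a nowhere vanishing form on $W_k$, the map $\Phi$ preserves $\Gamma(W_k,\cO)$, and this ring contains the $c\,\xi_i$. By Lemma~\ref{lem-c}(3), we also have $c\,\Phi(R_k^+[\xi])\subseteq R_k^+[\xi]$. Hence $c^dg_{\alpha\beta}$ lies in $B_k$, and its weight is at most $2N$.

The hypothesis now gives
\[v(g_{\alpha\beta})\geq\eta\wt g_{\alpha\beta}-d\,v(c),\qquad v(x_i)\geq\eta\wt x_i,\qquad v(\xi_i)\geq\eta\wt\xi_i-v(c).\]
Therefore $s\,v(z)\geq\eta sj-2qd\,v(c)$. Divide by $s$ and let $e\to\infty$.
\end{proof}

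\begin{proposition}\label{prop-log}
Suppose that $R$ has a simple $D$-submodule. Let $v$ be a divisorial valuation of $F$ with $v(c)>0$, and let $\eta>2d\,v(c)/N$. Suppose that $v(z)\geq\eta\wt z$ for all homogeneous $z\in B$ of weight at most $2N$. Then $v\geq0$ on $B$, and $v(\omega)\geq0$.
\end{proposition}
\begin{proof}
Rescale $v$ and $\eta$ so that $v$ has value group $\ZZ$. Choose a model over which $v$ spreads out, the values $v(\theta)$ and $v(\omega)$ are preserved, and the hypothesis passes to each $B_k$. By Lemma~\ref{lem-bounded}, $v$ is positive on the ideal $B_{k,+}$ spanned by the elements of positive weight. We may also arrange that the value of any given element of $B$ is preserved, so $v\geq0$ on $B$.

Take a fiber and an element $P$ as in Proposition~\ref{prop-idem}, with $p>-v(\theta)$. By Lemma~\ref{lem-charpoly}, the reduced characteristic polynomial $\chi$ of $P$ has coefficients in $B_k$. Restricting to the zero section shows that
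\[\chi(T)\equiv T^{p^d-r}(T-1)^r\pmod{B_{k,+}}.\]
Let $L$ be the completion of $F_k$ at $v$. By Hensel's lemma, $\chi$ is a product of two coprime polynomials over $L$, one of degree $r$. So some polynomial in $P$ is an idempotent of reduced rank $r$ in $\mathcal A\otimes L$. The index of $\mathcal A\otimes L$ divides both $r$ and $p^d$, and $0<r<p$. Thus $L$ splits $\mathcal A$, and by \eqref{eq-split} we have $\theta=\gamma-\mathsf C\gamma$ with $\gamma$ closed.

The log coordinates $t_i$ form a $p$-basis of $L$. Write
\[\gamma=\sum_i\gamma_i\,d\log t_i,\qquad\gamma_i=\sum_{0\leq\alpha_j<p}\gamma_{i\alpha}^p\,t^\alpha.\]
Then $\mathsf C\gamma=\sum_i\gamma_{i0}\,d\log t_i$. The residues of $t_2,\dots,t_{2d}$ form a $p$-basis of the residue field, so $v(\gamma_i)=\min_\alpha\big(p\,v(\gamma_{i\alpha})+\alpha_1\big)$. It follows that $v(\mathsf C\gamma)\geq v(\gamma)/p$.

If $v(\gamma)<0$, then $v(\mathsf C\gamma)>v(\gamma)$, and so $v(\gamma)=v(\theta)>-p$. In all cases, then, the integer $v(\mathsf C\gamma)$ is greater than $-1$. Since $\omega=d\theta=-d(\mathsf C\gamma)$, we conclude that $v(\omega)\geq0$.
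\end{proof}

Next we show that the poles of an operator, including those of its lower order terms, are bounded by the poles of symbols.

\begin{proposition}\label{prop-poles}
Let $w$ be a divisorial valuation of $K$, and let $\lambda\geq0$. Suppose that $\widetilde w(z)\geq-\lambda n$ for all $n$ and all $z\in\Gamma(U,\Sym^nT_U)$. Then $w(P)\geq-\lambda n$ for every $P\in D$ of order $n$.
\end{proposition}
\begin{proof}
We may assume that $P$ has a well-defined degree $e$. The formula $u(\sum a_\alpha\zeta^\alpha)=\min(w(a_\alpha)+\lambda|\alpha|)$ defines a valuation of $F$ that is nonnegative on $B$. Let $\epsilon>0$. Apply Lemma~\ref{lem-bounded} with $\eta=0$ and $N$ large. We obtain a fiber in which $P$ is defined, $w(P)$ is preserved, and $u(z)\geq-\epsilon\wt z$ for all homogeneous $z\in B_k$.

On the ring $K_k\langle\vartheta\rangle$ of crystalline operators, $w$ is multiplicative. Indeed, in the subring of operators with $w\geq0$, the element $t_1$ is normal, and the quotient by it is a domain, because its graded ring for the order filtration is a polynomial ring. Also, $\iota(\zeta_i)=\vartheta_i^p-\vartheta_i$, so $w(\iota(z))=p\,\widetilde w(z)$ for all $z\in K_k[\zeta]$.

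Let $T^s+\sum_ja_jT^{s-j}$ be the characteristic polynomial of left multiplication by $P$ on $\mathcal A$. It is a power of the reduced characteristic polynomial, so $a_j\in B_k$. The element $\iota(a_j)$ has degree $je$. Compute with the basis $\{x^\alpha\partial^\beta:0\leq\alpha_i,\beta_i<p\}$ over the center. The matrix entry from a basis element of order $l$ to one of order $l'$ has order at most $n+l-l'$, so $\iota(a_j)$ has order at most $jn$. Thus the components of $a_j$ have order at most $jn/p$ and weight at most $j\kappa/p$, where $\kappa=|e|+(m+1)n$. This gives
\[w(\iota(a_j))=p\,\widetilde w(a_j)\geq-j(\lambda n+\epsilon\kappa).\]
By the Cayley--Hamilton theorem and multiplicativity, $j\,w(P)\geq w(\iota(a_j))$ for some $j\geq1$. So $w(P)\geq-\lambda n-\epsilon\kappa$, and $\epsilon$ was arbitrary.
\end{proof}

\begin{theorem}\label{thm-discrepancy}
Suppose that $R$ has a simple $D$-submodule. The following holds for all large $N$. Let $v$ be a divisorial valuation of $F$ that is invariant under the $\Gm$-action defined by the weight. If $v(c)>0$, and $v\geq0$ on the elements of $B$ of weight at most $2N$, then $v(\mu)>0$.
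\end{theorem}
\begin{proof}
Since $c$ lies in the simple submodule, there is $P\in D$ with $P(c^2)=c$. Let $n_0\geq1$ be its order. We assume that $N>4d\deg c$ and $N>4d^2(m+1)n_0$.

Let $F_0\subseteq F$ be the subfield of weight zero, so that $F=F_0(\xi_1)$. By invariance, $v$ is the Gauss extension of its restriction to $F_0$ determined by $v(\xi_1)$. This restriction is divisorial or trivial. Set $\eta=4d\,v(c)/N$, and let $v'$ be the Gauss extension with $v'(\xi_1)=v(\xi_1)+\eta$. It is divisorial, and $v'(z)=v(z)+\eta\wt z$ for homogeneous $z$. We can compute the values of forms for both $v$ and $v'$ using $\xi_1$ together with log coordinates on $F_0$ (any transcendence basis, in the trivial case). Hence
\begin{equation}\label{eq-shift}
v'(\mu)=v(\mu)+d(m+1)\eta.
\end{equation}
We have $v(c)<v'(c)<2v(c)$, so Proposition~\ref{prop-log} applies to $v'$. Thus $v'\geq0$ on $B$ and $v'(\omega)\geq0$. In particular, $\lambda:=v'(\mu)\geq0$.

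For $f,g\in F$, the form $\{f,g\}\mu$ is a nonzero constant multiple of $df\wedge dg\wedge\omega^{d-1}$. Therefore
\begin{equation}\label{eq-bracket}
v'(\{f,g\})\geq v'(f)+v'(g)-\lambda.
\end{equation}
The restriction $w$ of $v'$ to $K$ is nontrivial, hence divisorial. Let $t_i$ be log coordinates for $w$, and let $z=\sum_{|\alpha|=n}a_\alpha\zeta^\alpha\in B$. The operation $t_i^{-1}\{t_i,-\}$ is $\pm\partial/\partial\zeta_i$, so \eqref{eq-bracket} gives $w(a_\alpha)\geq v'(z)-n\lambda\geq-n\lambda$. By Proposition~\ref{prop-poles}, $w(P)\geq-\lambda n_0$. Since $w(c)\geq w(P)+2w(c)$, we obtain $\lambda\geq w(c)/n_0\geq v(c)/n_0$. Finally, by \eqref{eq-shift},
\[v(\mu)\geq v(c)\Big(\frac1{n_0}-\frac{4d^2(m+1)}{N}\Big)>0.\qedhere\]
\end{proof}

\section{Finite generation and finite length}

\begin{theorem}\label{thm-fg}
If $R$ has a simple $D$-submodule, then $B$ is finitely generated and $Y=\Spec B$ has symplectic singularities.
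\end{theorem}
\begin{proof}
Let $C\subseteq B$ be the subalgebra generated by the elements of weight at most $2N$. Take $N$ so large that Theorem~\ref{thm-discrepancy} holds, that $W\to\Spec C$ is an open immersion, and that $C_c=B_c$. Then $c$ vanishes on the complement of $W$. Choose a $\Gm$-equivariant projective resolution $V\to\Spec C$ that is an isomorphism over $W$, such that $G=V\smallsetminus W$ is a simple normal crossing divisor.

Theorem~\ref{thm-discrepancy} applies to each component of $G$. So the canonical divisor $K_V=\operatorname{div}\mu$ is effective, and it is supported on $G$. The pair $(V,\frac12G)$ is klt and birational over $\Spec C$. By \cite[Theorem~1.2]{BCHM}, its log canonical ring is a finitely generated $C$-algebra; hence so is
\[\bigoplus_{s\geq0}H^0\big(V,s(2K_V+G)\big).\]
The divisor $2K_V+G$ is effective with support exactly $G$, so this ring surjects onto $\Gamma(W,\cO)=B$. Thus $B$ is finitely generated.

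We may now take $C=B$. The variety $Y$ is normal and has the same functions as its open subset $W$, so $Y\smallsetminus W$ has codimension at least two. Hence $\omega$ extends to a symplectic form on the smooth locus, and $\mu$ trivializes the canonical sheaf. We have seen that $\mu$ is regular on $V$, so $Y$ has canonical, and therefore rational Gorenstein, singularities. By \cite[Theorem~6]{Nam1}, a rational Gorenstein variety with a symplectic form on its smooth locus has symplectic singularities.
\end{proof}

For the next three results, we assume condition (3) of Theorem~\ref{THM-A}. Then $R$, being the order zero part of $B$, is finitely generated. We may take $U$ to be the smooth locus of $X=\Spec R$, so that $W$ is the preimage of $U$ in $Y=\Spec B$. The variety $Y$ is Cohen--Macaulay \cite{Beauville}, and is a finite union of symplectic leaves \cite[Theorem~2.3]{Kaledin}.

\begin{lemma}\label{lem-terminal}
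The singular locus of $Y$ has codimension at least four.
\end{lemma}
\begin{proof}
Otherwise it has a component $Z$ of codimension two. Choose $f_1,f_2\in R$ that vanish on $X\smallsetminus U$ and generate an ideal of height two. Their common zero set in $Y$ has codimension two and contains $Z$, so it agrees with $Z$ near a general point of $Z$.

Near such a point, $Y$ is analytically isomorphic to $(\CC^2/\Gamma)\times\CC^{2d-2}$ for a nontrivial finite group $\Gamma\subseteq\mathrm{SL}_2$ \cite{Reid}. On the smooth cover, $\omega$ extends to an invariant symplectic form, so it is nondegenerate on the fixed locus $\widetilde Z$. On the other hand, $\{f_1,f_2\}=0$, so $df_1\wedge df_2\wedge\omega^{d-1}=0$. Thus $\omega^{d-1}$ restricts to zero on the general fibers of $(f_1,f_2)$. This map is flat near $\widetilde Z$, so its fibers converge, as currents of integration, to a positive multiple of $\widetilde Z$. Hence $\omega^{d-1}\wedge\overline\omega^{d-1}$ vanishes on $\widetilde Z$, a contradiction.
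\end{proof}

\begin{proposition}\label{prop-quantize}
We have $\gr D=B$.
\end{proposition}
\begin{proof}
Let $Y^\circ$ be the smooth locus of $Y$, and $j\colon W\to Y^\circ$ the inclusion. By Lemma~\ref{lem-terminal}, $H^i(Y^\circ,\cO)=0$ for $i=1,2$. So the left $\cD_{Y^\circ}$-module $\mathcal H=R^1j_*\cO_W$ has global sections
\[H:=H^1(W,\cO)=\bigoplus_{n\geq0}H^1(U,\Sym^nT_U).\]

We show by induction on $r\geq1$ that every symbol of order $n$ lifts to a global section of $\cD^n/\cD^{n-r}$ on $U$. This is trivial for $r=1$; assume it for $r$. For a symbol $z$ of order $n$, choose local lifts $P_a$ with $P_a-P_b\in\cD^{n-r}$. The symbols of these differences define a class $\delta z\in H^1(U,\Sym^{n-r}T_U)$, which is the obstruction to lifting one step further. It does not depend on the chosen lift: by the inductive hypothesis, every section of $\cD^{n-1}/\cD^{n-r}$ lifts to $\cD^{n-1}/\cD^{n-r-1}$. Taking products and commutators of local lifts gives
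\[\delta(zz')=z\,\delta z'+z'\,\delta z\qquad\text{and}\qquad\delta\{z,z'\}=\{z,\delta z'\}-\{z',\delta z\}.\]
We must show that $\delta=0$. Write $X_z=\{z,-\}$ for the Hamiltonian vector field of $z$.

Suppose that $r\geq2$. By the first identity, there is an $\mathcal H$-valued $1$-form $\beta$ on $Y^\circ$ with $\beta(X_z)=\delta z$. By the second, $\beta$ is closed. Let $\varepsilon$ be the vector field that generates the grading by order. If $z$ has order $n$, then $[\varepsilon,X_z]=(n-1)X_z$, so the Lie derivative of $\beta$ along $\varepsilon$ is $(1-r)\beta$. Hence $\beta(\varepsilon)\in H$ has order $1-r<0$, and so it is zero. Cartan's formula now gives $(1-r)\beta=d(\beta(\varepsilon))=0$.

Suppose that $r=1$. Choose local volume forms $\nu_a$ on $U$, with $\nu_b=g_{ab}\nu_a$. Modulo $\cD^{n-2}$, there is a unique local lift $P_a$ of $z$ whose adjoint with respect to $\nu_a$ is $(-1)^nP_a$. Adjoints with respect to $\nu_a$ and $\nu_b$ differ by conjugation by $g_{ab}$, so $P_a-P_b$ has symbol $\pm\frac12X_z(g_{ab})/g_{ab}$. Thus $\delta z$ is, up to a scalar, the contraction of $X_z$ with the Atiyah class of the pullback of the canonical bundle of $U$. This line bundle extends from $W$ to $Y^\circ$. So $\delta z$ comes from $H^1(Y^\circ,\cO)=0$.
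\end{proof}

\begin{proposition}\label{prop-length}
The $D$-module $R$ has finite length.
\end{proposition}
\begin{proof}
Let $D_j$ be the part of $D$ of degree $j$, and set
\[\overline D=D_0\Big/\sum_{j>0}D_jD_{-j}.\]
Let $T$ be the one-dimensional torus that acts on $Y$ through the degree. By Proposition~\ref{prop-quantize}, $\gr\overline D$ is a Poisson quotient of the coordinate ring of the fixed scheme $Y^T$. The fixed locus of $T$ in a symplectic leaf of $Y$ is a smooth symplectic variety, whose tangent spaces are spanned by the Hamiltonian vector fields of $T$-invariant functions. Hence $\Spec\gr\overline D$ has finitely many symplectic leaves. By a theorem of Etingof and Schedler \cite{ES}, a filtered algebra whose graded ring is finitely generated and commutative, with finitely many symplectic leaves, has only finitely many finite-dimensional simple modules. So there is an integer $j_1$ bounding the integer eigenvalues of $E$ on finite-dimensional $\overline D$-modules.

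Let $M$ be a nonzero subquotient of $R$. Its lowest graded piece $M_j$ is a finite-dimensional $\overline D$-module on which $E$ acts by $j$, so $j\leq j_1$. Therefore the length of $R$ is at most $\dim R_{\leq j_1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM-A}]
The implication (1)$\Rightarrow$(2) is clear, (2)$\Rightarrow$(3) is Theorem~\ref{thm-fg}, and (3)$\Rightarrow$(1) is Proposition~\ref{prop-length}. Assume (3). The ring $R$ is finitely generated, and is a direct summand of the klt ring $B$, so it is of klt type \cite[Theorem~1.1]{Zhuang}. A symplectic variety whose singular locus has codimension at least four is terminal \cite{Nam2}, so $Y$ is terminal by Lemma~\ref{lem-terminal}. Finally, $\gr D=B$ is finitely generated and commutative, so $D$ is finitely generated and Noetherian on both sides.
\end{proof}

\section{Applications}

Hilbert's finiteness theorem rests on a Reynolds operator. Theorem~\ref{THM-A} gives much more from a weaker input.

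\begin{corollary}\label{cor-invariants}
Let $S=\CC[V]$, let $G\subseteq\mathrm{GL}(V)$ be any subgroup, and suppose that $R=S^G\neq\CC$. If $\Hom_R(S,R)\neq0$, then all the conclusions of Theorem~\ref{THM-A} hold for $R$. In particular, they hold if $G$ is reductive.
\end{corollary}
\begin{proof}
Let $0\neq\rho\in\Hom_R(S,R)$. For $P\in D_{S|\CC}$, the restriction of $\rho\circ P$ to $R$ lies in $D_{R|\CC}$. Since $S$ is a simple $D_{S|\CC}$-module, every nonzero $D_{R|\CC}$-submodule of $R$ contains $\rho(S)$. The intersection of all nonzero submodules is therefore simple.
\end{proof}

\begin{example}
If $R$ is a non-Noetherian ring of linear invariants, such as Nagata's \cite{Nagata}, then every nonzero $D_{R|\CC}$-submodule of $R$ properly contains another nonzero submodule. The same is true for every finitely generated normal graded domain that is not of klt type.
\end{example}

\begin{corollary}\label{cor-simple}
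Let $R'$ be a finitely generated $\NN$-graded domain with $R'_0=\CC$, not necessarily normal. If $D_{R'|\CC}$ is a simple ring, then it is finitely generated, and left and right Noetherian.
\end{corollary}
\begin{proof}
We may assume that $R'\neq\CC$. Let $R$ be the normalization of $R'$. Let $\mathcal P$ and $\mathcal Q$ be the spaces of differential operators from $R$ to $R'$ and from $R'$ to $R$, respectively. Both are nonzero, and $\mathcal P\subseteq D_{R|\CC}$.

If $J$ is a nonzero $D_{R|\CC}$-submodule of $R$, then $\mathcal PJ\subseteq J$ is a nonzero $D_{R'|\CC}$-submodule of $R'$. The annihilator of $R'/\mathcal PJ$ is a nonzero ideal of $D_{R'|\CC}$, so $\mathcal PJ=R'$ and $1\in J$. Thus Theorem~\ref{THM-A} applies to $R$.

By simplicity, we can write $1=\sum_{i=1}^sp_iq_i$ with $p_i\in\mathcal P$ and $q_i\in\mathcal Q$. The map $a\mapsto(q_iap_j)$ identifies $D_{R'|\CC}$ with $eM_s(D_{R|\CC})e$, where $e=(q_ip_j)$ is idempotent. Such a corner of a finitely generated Noetherian algebra is again finitely generated and Noetherian \cite{MS}.
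\end{proof}

We end by returning to reduction modulo $p$.

\begin{theorem}\label{thm-lift}
Let $R$ be a finitely generated flat graded $\ZZ$-algebra such that $R\otimes\CC$ is admissible and satisfies the conditions of Theorem~\ref{THM-A}. For all but finitely many primes $p$, the map
\[D^n_{R|\ZZ}\otimes\FF_p\longrightarrow D^n_{(R/pR)|\FF_p}\]
is surjective for every $n<p$.
\end{theorem}
\begin{proof}
The rings $B$ and $D$ are defined over $\QQ$. Choose generators $z_1,\dots,z_s$ of $B$, each of pure order, and operators $P_i$ with symbols $z_i$, all defined over $\QQ$. For a suitable $A=\ZZ[1/l]$, the $P_i$ lie in $D_{R\otimes A|A}$ and are crystalline operators on the smooth locus $U_A$.

Let $B_A=A[z_1,\dots,z_s]$. After enlarging $l$, each $B_A/pB_A$ with $p\nmid l$ is a normal domain whose spectrum contains $T^*U_{\FF_p}$ with complement of codimension at least two. So the $z_i$ generate $\Gamma(T^*U_{\FF_p},\cO)$. An operator on $R/pR$ of order $n<p$ has its symbol in $\Gamma(U_{\FF_p},\Sym^nT)$. We can therefore subtract from it the reduction of a polynomial in the $P_i$ of order $n$, and lower its order. By induction, it lifts to $D^n_{R\otimes A|A}=D^n_{R|\ZZ}\otimes A$. As $l$ is invertible modulo $p$, this suffices.
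\end{proof}

The grading enters most seriously in Lemma~\ref{lem-lower}, where it allows finitely many operators to do the work of all of $D$. This suggests the following question.

\begin{question}
Does Theorem~\ref{THM-A} hold for the ring of functions on every smooth quasi-affine variety?
\end{question}

\end{document}
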